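\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{On an analytic natural system on $S^2$\\ whose second integral has degree six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit family of natural Hamiltonian systems on the sphere $S^2$ with a second integral of degree six in the momenta. The metric, the nonconstant potential and the integral are rational and have no singularities on the sphere. Every polynomial integral is a polynomial in the energy and this sextic integral, so the degree cannot be lowered.
\end{abstract}

\section{Introduction}

We describe motion on the unit sphere by the position $x\in\mathbb R^3$ and the angular momentum $J=p\times x$. They satisfy $|x|=1$, $x\cdot J=0$ and
\[
\{J_i,J_j\}=\varepsilon_{ijk}J_k,\qquad \{J_i,x_j\}=\varepsilon_{ijk}x_k,\qquad \{x_i,x_j\}=0 .
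\]
A Hamiltonian on $T^*S^2$ is \emph{natural} if it is a positive definite quadratic form in the momenta plus a function of $x$. It is integrable when it has one more independent integral. If this integral is polynomial in the momenta, one asks for the least degree it can have.

Degrees one and two are classified, see \cite{kol,bmmt}. Degrees three and four are represented by the Goryachev--Chaplygin and Kowalevski tops and by a number of related families \cite{sel,hs,dm,yeh,val13}. In particular, Tsiganov \cite{ts04} derived from the reflection equation a family with a quartic integral that contains the Kowalevski--Goryachev--Chaplygin system. Its coefficients are in general singular somewhere on the sphere.

Much less is known beyond degree four. Sextic integrals occur on noncompact surfaces and for singular potentials \cite{gaf,ts17,pt}. The Zoll metrics of revolution in \cite{val20,dmps} have integrals of higher degree, but they also have a linear one. Kiyohara \cite{kiy} found geodesic flows on $S^2$ with integrals of any degree, and Matveev \cite{mat} showed that this construction gives arbitrarily large least degree. These metrics are $C^\infty$ but not analytic, and there is no potential. The survey \cite[\S3.1]{bmmt} points out the lack of examples of degree at least five and asks for one of degree five with a nonconstant potential.

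Here we give real-analytic natural systems on $S^2$ with a nonconstant potential and least degree exactly six (Theorems \ref{t2} and \ref{t3}). To our knowledge, no analytic natural system on $S^2$ with least degree above four has appeared in the literature. We do not settle the case of degree five, and our family does not contain the quartic systems of \cite{ts04}.

Kowalevski's integral \cite{kow} is a product $K_1K_2$ of two quadratic polynomials in the momenta, neither of which is conserved. Ours has the form $K_1^2K_2$. Products of unequal powers, with linear factors, are also the starting point of \cite{kiy}. We obtain $K_1$ and $K_2$ from parabolas that touch a plane cubic at two points.

\section{Generic case}

Let $\Gamma(X,Y)$ be an irreducible cubic polynomial. We parametrize smooth arcs of the curve $\Gamma=0$ by the time $\xi$ of the flow
\begin{equation}\label{flow}
dX/d\xi=\Gamma_Y,\qquad dY/d\xi=-\Gamma_X .
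\end{equation}
A configuration is a pair of points $P_1,P_2$ of the curve, with coordinates $\xi_1,\xi_2$. The conjugate momenta are $z_1,z_2$. We assume that the tangents at $P_1$ and $P_2$ meet at a point $P_0$ and that $P_0,P_1,P_2$ are not collinear.

Introduce a spectral parameter $z$ and put
\[
\tau_1=\frac{z-z_2}{z_1-z_2},\qquad \tau_2=\frac{z-z_1}{z_2-z_1},
\]
so that $\tau_1+\tau_2=1$ and $z=z_1\tau_1+z_2\tau_2$. Polynomials of degree at most two in $z$ are then the same as quadratic forms in $\tau_1,\tau_2$. The parabola
\begin{equation}\label{par}
\bigl(X(z),Y(z)\bigr)=\tau_1^2P_1+2\tau_1\tau_2P_0+\tau_2^2P_2
\end{equation}
touches the cubic at $P_i$ when $z=z_i$. Restriction to this parabola identifies affine functions of $X,Y$ with quadratic forms in $\tau_1,\tau_2$. The two tangencies give
\begin{equation}\label{uv}
\Gamma\bigl(X(z),Y(z)\bigr)=u^2v .
\end{equation}
Here $u$ is a nonzero multiple of $\tau_1\tau_2$, $v$ is a quadratic form in $\tau_1,\tau_2$, and the coefficients of both depend on $\xi_1,\xi_2$ only.

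Fix a constant $\kappa\ne0$ and two affine functions $A(X,Y)$, $C(X,Y)$ with constant coefficients. Where $A,u,v$ are linearly independent, define $H,K_1,K_2$ by the identity in $z$
\begin{equation}\label{exp}
\kappa z^2+C=HA+K_1u+K_2v .
\end{equation}
Each of $H,K_1,K_2$ is a quadratic form in $z_1,z_2$ plus a function of $\xi_1,\xi_2$. The three quadratic forms are linearly independent and do not involve $C$. The product $K_1^2K_2$ does not depend on the normalization of $u$.

\begin{theorem}\label{t1}
The functions $H$ and $\mathcal F=K_1^2K_2$ are in involution.
\end{theorem}

\begin{proof}
Fix a point of the phase space with $z_1z_2(z_1-z_2)\neq0$. The value of $\{H,\mathcal F\}$ at this point is a polynomial in the three coefficients of $C$. By choosing them we can give $H,K_1,K_2$ arbitrary values at the point. It is therefore enough to treat the case in which $K_1K_2\ne0$ and $|K_2/K_1|$ is small. Put $U=K_1u$ and $V=K_2v$. Then $U(2V-U)$ has degree exactly four in $z$ and does not vanish at $z=0$.

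By (\ref{uv}) and (\ref{exp}), the polynomials $X(z),Y(z),U(z)$ satisfy
\begin{equation}\label{Psi}
\Psi:=U^2\bigl(\kappa z^2+C(X,Y)-HA(X,Y)-U\bigr)-\mathcal F\,\Gamma(X,Y)=0 .
\end{equation}
Consider the polynomial vector $n(z)=(\Psi_X,\Psi_Y,\Psi_U)$, whose last component is $U(2V-U)$. Its components have no common complex root. Indeed, differentiating (\ref{Psi}) in $z$ shows that $2\kappa zU^2=0$ at such a root. But $\Psi_U\ne0$ at $z=0$, and at the roots of $U$ we have
\begin{equation}\label{ni}
n(z_i)=-\mathcal F\,\bigl(\Gamma_X(P_i),\Gamma_Y(P_i),0\bigr)\ne0 .
\end{equation}

Let $\delta,\delta'$ be tangent vectors to the phase space that annihilate $H$ and $\mathcal F$. Apply them to (\ref{Psi}) at fixed $z$. We find that
\[
e=(\delta X,\delta Y,\delta U),\qquad e'=(\delta'X,\delta'Y,\delta'U)
\]
satisfy $e\cdot n=e'\cdot n=0$. Since the components of $n$ are coprime, $e\times e'=\nu n$ for a polynomial $\nu(z)$. The components of $e\times e'$ have degree at most four and $\Psi_U$ has degree four, so $\nu$ is a constant.

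Now vary the relations $U(z_i)=0$ and $(X(z_i),Y(z_i))=P_i$, using (\ref{flow}). At $z=z_i$ this gives
\[
e=(\Gamma_Y,-\Gamma_X,0)\,\delta\xi_i-(X_z,Y_z,U_z)\,\delta z_i ,
\]
and likewise for $e'$. The first two components of $e\times e'$ at $z_i$ are therefore
\[
-U_z(z_i)\,(dz_i\wedge d\xi_i)(\delta,\delta')\;(\Gamma_X,\Gamma_Y).
\]
Comparing with (\ref{ni}), we obtain
\[
\sum_{i=1}^2(dz_i\wedge d\xi_i)(\delta,\delta')
=\nu\mathcal F\left(\frac1{U_z(z_1)}+\frac1{U_z(z_2)}\right)=0,
\]
because $U$ is a quadratic polynomial with roots $z_1,z_2$. Thus $\ker dH\cap\ker d\mathcal F$ is isotropic. Its dimension is at least two, so it is Lagrangian, and $\{H,\mathcal F\}=0$.
\end{proof}

The use of the zeros of a polynomial as canonical variables is familiar from Sklyanin's method \cite{skl}. The last step of the proof is an elementary analogue of the fact that the lines on a cubic threefold form a Lagrangian surface, see \cite{dom}.

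\section{The system on the sphere}

A general cubic gives only a local system, whose kinetic energy may be indefinite. We now choose a nodal cubic for which everything extends to $S^2$.

Fix numbers $0<a_1<a_2$, $b>0$ and $c\in\mathbb R$, and define $\alpha,\beta,\gamma$ by
\[
g(t)=\Bigl(1-\frac t{a_1}\Bigr)\Bigl(1-\frac t{a_2}\Bigr)(1+bt)=1+\alpha t+\beta t^2+\gamma t^3 .
\]
In particular $\gamma=b/(a_1a_2)>0$. We need the following polynomials in $x$:
\begin{gather*}
s=a_1+a_2-a_1x_1^2-a_2x_2^2,\qquad q=a_1a_2x_3^2,\qquad y=\gamma q=bx_3^2,\\
Z=1+bs+b^2q,\qquad G=\frac{4(a_2-a_1)^2}{a_1a_2}\,x_1^2x_2^2\,Z,\\
B_0=1+sy+qy^2,\qquad B_1=\alpha-\beta qy-\gamma s^2-2sy^2,\\
B_2=\alpha y+\beta(1+sy)+\gamma s(2+sy),\qquad \Delta=B_1^2-4B_0B_2,\\
Q(t)=yt^2+(1+\beta q+sy)\,t-s-qy .
\end{gather*}
With $\chi(t)=t^2-st+q$, comparison of coefficients gives
\begin{equation}\label{div}
g(t)(1+yt)=B_0+B_1t+B_2t^2+\gamma\,\chi(t)\,Q(t).
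\end{equation}
Put
\[
N=\Delta+y^2G,\qquad \varphi=\frac{y\Delta+\gamma G}{N},
\]
and introduce three quadratic polynomials in the momenta:
\begin{gather*}
W=a_1J_1^2+a_2J_2^2,\qquad M=W+bq\,|J|^2+c,\\
L=B_0J_1J_2+\frac{b\,x_3J_3}{a_2-a_1}\Bigl(a_2Q(a_1)\,x_1J_2-a_1Q(a_2)\,x_2J_1\Bigr).
\end{gather*}

\begin{theorem}\label{t2}
The polynomial $N$ is positive on $S^2$. The functions
\begin{align}
H&=(1+bs)|J|^2-bW+\varphi M,\label{H}\\
F&=\frac{ZM}{N}\left(L+\frac{x_1x_2\,y\,\Delta}{N}\,M\right)^2\label{F}
\end{align}
are real-analytic on $T^*S^2$, functionally independent and in involution. The Hamiltonian $H$ is natural, with potential $c\varphi$. The function $\varphi$ is nonnegative and vanishes exactly at the four points $(\pm1,0,0)$, $(0,\pm1,0)$.
\end{theorem}

\begin{proof}
In Steps 1--4 we work at a generic point of the sphere and identify (\ref{H}) and (\ref{F}) with the functions of Theorem \ref{t1}.

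\medskip
\emph{Step 1: coordinates.} Put $a_3=0$ and $f(t)=t(t-a_1)(t-a_2)$. Then
\begin{equation}\label{chi}
\chi(a_k)=f'(a_k)\,x_k^2,\qquad k=1,2,3,
\end{equation}
so the roots $0\le\lambda_1\le a_1\le\lambda_2\le a_2$ of $\chi$ are the sphero-conical coordinates. They are the eigenvalues of the form $W$ on the plane $x\cdot J=0$. Their conjugate momenta $\pi_i$ satisfy the classical separation relations
\begin{equation}\label{sep}
-4f(\lambda_i)\,\pi_i^2=\lambda_i|J|^2-W .
\end{equation}
We write $D=(\lambda_1-\lambda_2)^2$ and note that
\[
B_0=(1+y\lambda_1)(1+y\lambda_2),\qquad G=-4g(\lambda_1)g(\lambda_2).
\]

In Theorem \ref{t1} take
\[
\Gamma=XY-X^3g(Y/X),\qquad A=Y,\qquad C=-cX,\qquad \kappa=-4a_1a_2 .
\]
The curve is parametrized by $P(t)=(t,t^2)/g(t)$. On it $X\Gamma_X+Y\Gamma_Y=-XY$, so (\ref{flow}) gives $d\xi=dt/t$. We let $P_i=P(\lambda_i)$. Then $\xi_i=\ln\lambda_i$ and $z_i=\lambda_i\pi_i$ are canonical coordinates on $T^*S^2$.

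\medskip
\emph{Step 2: five lines.} To an affine function $T(X,Y)$ attach the polynomial $\widehat T(t)=g(t)T(P(t))$. The functions $1,X,Y$ go to $g,t,t^2$. In this way affine functions correspond bijectively to polynomials of degree at most three whose $t^3$-coefficient is $\gamma$ times their constant term. Define five affine functions by
\begin{gather*}
\widehat\Lambda=\frac{\chi(t)(1+yt)}q,\qquad
\widehat T_i=\Bigl(1-\frac t{\lambda_i}\Bigr)^2(1+\gamma\lambda_i^2t),\quad i=1,2,\\
\widehat T_3=(1+yt)^2\Bigl(1+\frac t{qy}\Bigr),\qquad
\widehat\Lambda'=(1+\gamma\lambda_1^2t)(1+\gamma\lambda_2^2t)\Bigl(1+\frac t{qy}\Bigr).
\end{gather*}
The line $\Lambda=0$ is the chord $P_1P_2$. The lines $T_i=0$ are the tangents at the three points where it meets the cubic, and $\Lambda'=0$ is its classical satellite line \cite{sal}. Subtracting polynomials we get, for $\{i,j\}=\{1,2\}$,
\begin{equation}\label{lines}
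\begin{gathered}
T_i=\Lambda+\frac{(\lambda_i-\lambda_j)(1+y\lambda_i)}q\Bigl(X-\frac Y{\lambda_i}\Bigr),\\
T_3=\Lambda+\frac{B_0}{qy}(X+yY),\qquad
\Lambda'=T_3+\frac{\gamma D}{qy}(qyX+Y).
\end{gathered}
\end{equation}
The cubic polynomial $T_1T_2T_3-\Lambda^2\Lambda'$ vanishes on the curve, so it is a multiple of $\Gamma$. We find the factor from (\ref{lines}) at the point $\Lambda=Y=0$, where $\Gamma=-X^3$. The result is
\begin{equation}\label{sat}
T_1T_2T_3-\Lambda^2\Lambda'=\frac{DB_0^2}{q^3y}\,\Gamma .
\end{equation}

\medskip
\emph{Step 3: the factorization (\ref{uv}).} On the parabola (\ref{par}) the functions $\Lambda,T_1,T_2$ are proportional to $\tau_1\tau_2,\tau_2^2,\tau_1^2$ respectively. We choose $u=q\Lambda/B_0$. The forms $X,Y,u$ are a basis of the quadratic forms in $\tau_1,\tau_2$. Let $\ell$ denote the coefficient of $u$ in this basis. The affine functions $1,\Lambda,T_1,T_2$ all have constant term $1$, so $\ell$ takes the value $B_0/q$ on each of them. Since
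\[
T_j=T_j(P_i)\,\tau_i^2=\frac{D(1+y\lambda_j)}{\lambda_j^2\,g(\lambda_i)}\,\tau_i^2 ,
\]
we have
\begin{equation}\label{ell}
\ell(\tau_i^2)=\frac{\lambda_j^2\,g(\lambda_i)(1+y\lambda_i)}{qD},\qquad
\ell(\tau_1^2)\,\ell(\tau_2^2)=-\frac{GB_0}{4D^2}.
\end{equation}

Define a quadratic form in the momenta and a quadratic polynomial in $t$ by
\[
\mathcal B(\pi_1,\pi_2)=\frac{\ell(z^2)}q=\frac1q\,\ell\bigl((\lambda_1\pi_1\tau_1+\lambda_2\pi_2\tau_2)^2\bigr),
\qquad B(t)=\mathcal B(\lambda_2-t,\lambda_1-t).
\]
By (\ref{ell}), $B(\lambda_i)=g(\lambda_i)(1+y\lambda_i)$. Also $B(0)=q\,\ell(1)=B_0$. These three values and (\ref{div}) show that
\[
B(t)=B_0+B_1t+B_2t^2 .
\]
The discriminant $\Delta$ of $B$ is $D$ times the discriminant of $\mathcal B$. With $m=\ell(\tau_1\tau_2)$ this reads
\begin{equation}\label{disc}
D\Delta=4D^2m^2+GB_0 .
\end{equation}
Hence on the parabola
\[
\frac{T_1T_2}{\Lambda^2}=\frac{m^2}{\ell(\tau_1^2)\,\ell(\tau_2^2)}=1-\frac{D\Delta}{GB_0}.
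\]
The left side of (\ref{sat}) therefore equals $-\Lambda^2\bigl(D\Delta\,T_3/(GB_0)+\Lambda'-T_3\bigr)$. Substituting (\ref{lines}) we arrive at
\begin{equation}\label{v}
\Gamma=u^2v,\qquad -Gv=(\Delta+y^2G)\,X+(y\Delta+\gamma G)\,Y+y\Delta\,u .
\end{equation}

\medskip
\emph{Step 4: the expansion (\ref{exp}).} Put $H_0=(1+bs)|J|^2-bW$. Multiplying (\ref{sep}) by $1+b\lambda_i$ and using $\chi(\lambda_i)=0$ gives
\[
\kappa\lambda_i\,g(\lambda_i)\,\pi_i^2-c=\lambda_iH_0-M .
\]
It follows that
\[
\kappa z^2-cX=H_0Y-MX+\kappa q\mathcal B\,u,
\]
since the two sides agree at $z=z_1$, at $z=z_2$ and under $\ell$. By (\ref{disc}), $N>0$ at a generic point, so we can eliminate $X$ with (\ref{v}). This yields
\[
H=H_0+\varphi M,\qquad K_1=\kappa q\mathcal B+\frac{y\Delta}NM,\qquad K_2=\frac{GM}N .
\]
The first formula is (\ref{H}).

It remains to express $\mathcal B$ in terms of $J$. The covector with components $(\lambda_2-t,\lambda_1-t)$ is $d\chi(t)$. By (\ref{chi}),
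\[
\mathcal B(dx_k)=\frac{B(a_k)}{4f'(a_k)^2x_k^2}.
\]
Let $\{i,j,k\}=\{1,2,3\}$. On the covector $dx_k$ we have $J_k=0$ and $J_iJ_j=-x_ix_j$. Thus $J_2J_3$, $J_3J_1$, $J_1J_2$ are a basis of the quadratic forms, and
\[
\mathcal B=-\sum_{k=1}^3\frac{B(a_k)}{4f'(a_k)^2x_k^2}\,\frac{J_iJ_j}{x_ix_j}.
\]
Here $B(a_3)=B_0$, while $B(a_k)=-\gamma f'(a_k)x_k^2Q(a_k)$ for $k=1,2$ by (\ref{div}). Inserting these values gives $x_1x_2\,\kappa q\mathcal B=L$. Consequently
\[
K_1^2K_2=\frac{4(a_2-a_1)^2}{a_1a_2}\,F,
\]
and Theorem \ref{t1} gives $\{H,F\}=0$ on a dense open set.

\medskip
\emph{Step 5: positivity.} On the whole sphere $y\ge0$, $G\ge0$, $Z\ge1$ and $B_0\ge1$. By (\ref{disc}) and continuity, $D\Delta\ge GB_0$ everywhere. So $\Delta>0$ wherever $x_1x_2\neq0$.

On the circle $x_j=0$, where $j=1$ or $2$, one root of $\chi$ is $a_j$. Call the other root $\mu\ge0$. Then
\begin{equation}\label{mirror}
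B_0+B_1t+B_2t^2=(1+y\mu)\bigl(g(t)-\gamma(t-a_j)\chi(t)\bigr).
\end{equation}
Indeed, both sides are quadratic in $t$ and agree at $t=0,a_j,\mu$. This proves (\ref{mirror}) for $\mu\ne0,a_j$, and the remaining cases follow by continuity. The quadratic (\ref{mirror}) vanishes at $a_j$, so its discriminant is the square of its derivative there:
\[
\Delta=(1+y\mu)^2g'(a_j)^2>0 .
\]
Thus $N\ge\Delta>0$ on $S^2$. The functions $H$ and $F$ are therefore analytic and commute everywhere. Moreover $\varphi\ge0$, with equality exactly when $x_3=x_1x_2=0$.

At any point of $S^2$ choose coordinates $\eta_1,\eta_2$ in the plane $x\cdot J=0$ such that $|J|^2=\eta_1^2+\eta_2^2$ and $W=\lambda_1\eta_1^2+\lambda_2\eta_2^2$. The quadratic parts of $H$ and $M$ become
\begin{equation}\label{h}
\begin{aligned}
h&=(1+\varphi\lambda_1)(1+b\lambda_2)\,\eta_1^2+(1+\varphi\lambda_2)(1+b\lambda_1)\,\eta_2^2,\\
M-c&=\lambda_1(1+b\lambda_2)\,\eta_1^2+\lambda_2(1+b\lambda_1)\,\eta_2^2 .
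\end{aligned}
\end{equation}
So $h$ is positive definite.

Finally, at a generic point the sextic part $F_6$ of $F$ is nonzero and has the real factor $M-c$, which is not proportional to $h$. Hence $F_6$ is not proportional to $h^3$. The Jacobian of $(H,F)$ with respect to the momenta then has a nonzero leading term, so $H$ and $F$ are independent on a dense open set.
\end{proof}

\section{Absence of integrals of lower degree}

A polynomial integral means here a function on $T^*S^2$ that commutes with $H$ and is polynomial in the momenta, with smooth and possibly complex coefficients.

\begin{theorem}\label{t3}
Let $0<a_1<a_2$, $b>0$ and $c\ne0$. Every polynomial integral of (\ref{H}) is a polynomial in $H$ and $F$ with constant coefficients. In particular, every polynomial integral of degree at most five is a polynomial in $H$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{l1}
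If $c\neq0$, every polynomial integral $I$ commutes with $F$.
\end{lemma}

\begin{proof}
The substitution $J\to\sqrt{-1}\,J$, $c\to-c$ changes the signs of $H$ and $F$ and preserves involutivity. So we may assume that $c<0$. Taking real and imaginary parts, we may also assume that $I$ is real.

The homogeneous parts of $I$ satisfy $\{I_k,h\}=-\{I_{k+2},c\varphi\}$. The operator $I_k\mapsto\{I_k,h\}$ has analytic coefficients. Its symbol is multiplication by a nonzero linear form, which is injective. By elliptic regularity and descending induction on $k$, the function $I$ is analytic.

If $dH\wedge dF\wedge dI\equiv0$, then $dI$ is a combination of $dH$ and $dF$ on a dense set, and $\{I,F\}=0$. Suppose instead that this three-form is not identically zero. It is then nonzero on a dense open set, and we derive a contradiction.

The potential $c\varphi$ attains its maximum $0$ at exactly four points. Surround them by disjoint closed discs, and take $E_0<0$ such that $c\varphi<E_0$ outside the discs. By Sard's theorem there is a point $\zeta\in T^*S^2$ over the complement of the discs with two properties: $E=H(\zeta)$ lies in $(E_0,0)$ and is a regular value of $H$, and $(H,F,I)(\zeta)$ is a regular value of the proper map $(H,F,I)$.

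The fibres of this map near $\zeta$ are compact curves. So all orbits near $\zeta$ are closed, and their period is a smooth function. By the period--energy relation \cite{gor}, the period is locally a function of $H$. Let $T$ be its value at $\zeta$, and let $\mathcal M$ be the component of $\{H=E\}$ through $\zeta$. The time-$T$ map is analytic and is the identity on an open subset of $\mathcal M$, hence on all of $\mathcal M$. Thus $\mathcal M$ carries a circle action without fixed points and is a closed Seifert manifold. If the fundamental group of such a manifold is infinite, it has an infinite cyclic normal subgroup \cite[Lemma 3.2]{sco}.

On the other hand, $\mathcal M$ projects onto a component $\Sigma$ of $\{c\varphi\le E\}$. This component contains the complement of the discs and omits the four maxima, so it is a sphere with at least four holes. The manifold $\mathcal M$ is a circle bundle over $\Sigma$ with the fibres over $\partial\Sigma$ collapsed to points. Therefore $\pi_1(\mathcal M)\cong\pi_1(\Sigma)$ is free of rank at least three. Such a group has no infinite cyclic normal subgroup, a contradiction.
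\end{proof}

Next we use the holomorphic coefficient of Birkhoff and Kolokoltsov \cite{kol}. Let $w$ be a local isothermal complex coordinate for the kinetic energy. Write $p,\bar p$ for the momenta conjugate to $w,\bar w$, so that $h=\rho\,p\bar p$ with $\rho>0$. A homogeneous polynomial of degree $n$ has a unique expansion
\begin{equation}\label{four}
I_n=\sum_{k=0}^n e_k(w,\bar w)\,h^kp^{\,n-2k},
\end{equation}
and each summand is globally defined. If $e_k$ is the first coefficient that is not identically zero, then the term of lowest order in $h$ in $\{I_n,h\}$ is $\pm\rho\,(\partial e_k/\partial\bar w)\,h^kp^{\,n-2k+1}$. So $\{I_n,h\}=0$ forces $e_k$ to be holomorphic. In particular,
\[
F_6=\theta(w)\,p^6+O(h)
\]
with $\theta$ holomorphic.

\begin{lemma}\label{l2}
The coefficient $\theta$ has a simple zero.
\end{lemma}

\begin{proof}
On the circle $x_1=0$ the roots of $\chi$ are $a_1$ and $\mu=a_2x_3^2$. Write $J=(J_1,\,x_3\eta,\,-x_2\eta)$, so that $W=a_1J_1^2+\mu\eta^2$. From (\ref{div}) and (\ref{mirror}) we get $Q(a_2)=(1+y\mu)(a_2-a_1)$, and therefore
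\[
L=(1+y\mu)(1+ba_1)\,x_3J_1\eta,\qquad F_6=\frac ZN\,(M-c)\,L^2 .
\]
Choose along the circle a smooth field of complex covectors with
\[
J_1^2=\frac{1+\varphi\mu}{1+b\mu},\qquad \eta^2=-\frac{1+\varphi a_1}{1+ba_1}.
\]
By (\ref{h}), on this field $h=0$ and $M-c=a_1-\mu$. After complex conjugation if necessary, it has $\bar p=0$ and $p\neq0$. Hence, where $x_3\neq0$, the restriction of $\theta$ to the circle is $a_1-a_2x_3^2$ times a smooth nonvanishing function. Since $0<a_1<a_2$, it has a simple zero at $x_3^2=a_1/a_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $I_n$ be the leading homogeneous part of a polynomial integral $I$. It commutes with $h$, and by Lemma \ref{l1} it commutes with $F_6$. Let $e_k$ be the first nonzero coefficient in (\ref{four}); it is holomorphic. The term of lowest order in $h$ in $\{I_n,F_6\}=0$ gives
\[
\frac{e_k'}{e_k}=r\,\frac{\theta'}{\theta},\qquad r=\frac{n-2k}6 .
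\]
Taking residues at the simple zero of $\theta$ shows that $r$ is a nonnegative integer. Then $e_k=\sigma\theta^r$ for a constant $\sigma$.

The difference $I_n-\sigma h^kF_6^r$ again commutes with $h$ and $F_6$, and its expansion (\ref{four}) starts at a larger $k$. After finitely many steps we find that $I_n$ is a polynomial in $h$ and $F_6$. Subtracting from $I$ the same polynomial in $H$ and $F$ lowers its degree. Induction on $n$ completes the proof.
\end{proof}

\section{Special cases}

For small $b$ the system is a perturbation of free motion on the round sphere. At $b=0$ we have $\Delta=(a_2-a_1)^2/(a_1a_2)^2$, and so
\begin{align*}
H&=|J|^2+b\Bigl(s|J|^2-W+(x_3^2+4x_1^2x_2^2)(W+c)\Bigr)+O(b^2),\\
F&=\frac{a_1^2a_2^2}{(a_2-a_1)^2}\,J_1^2J_2^2\,(a_1J_1^2+a_2J_2^2+c)+O(b).
\end{align*}
This limit allows a short independent check. On the great circle orthogonal to $J$, the mean values of $x_i^2$ and $x_3^2+4x_1^2x_2^2$ are $\frac12(1-J_i^2/|J|^2)$ and $\frac12+\frac32J_1^2J_2^2/|J|^4$. The mean value of the coefficient of $b$ in $H$ is thus
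\[
\frac{(a_1+a_2)|J|^2+c}2+\frac{3\,J_1^2J_2^2\,(W+c)}{2|J|^4}.
\]
It is a function of $|J|^2$ and $F|_{b=0}$, as averaging theory requires.

The Kowalevski top stays integrable after Goryachev's term, a multiple of $x_3^{-2}$, is added to it, and the family in \cite{ts04} has a similar term. Our system has one too. Take $C=d-cX$ in Theorem \ref{t1} and use the expansion
\[
1=\frac{B_0}q\,u+\Bigl(\alpha-y+\frac sq\Bigr)X+\Bigl(\beta+\gamma s-\frac1q\Bigr)Y,
\]
which is read off from $g-\widehat\Lambda$. Step 4 then shows that $H=H_0+\varphi M$ and (\ref{F}) remain in involution after the replacements
\[
H_0\to H_0+d\Bigl(\beta+\gamma s-\frac1q\Bigr),\quad
M\to M-d\Bigl(\alpha-y+\frac sq\Bigr),\quad
L\to L+\frac{d\,x_1x_2B_0}q .
\]
The added potential is singular only on the equator $x_3=0$. At $b=0$ it equals $d(1-x_3^{-2})/(a_1a_2)$.

The functions (\ref{H}) and (\ref{F}) are invariant under $(x,J)\to(-x,J)$. They therefore define an analytic natural system on the projective plane, and Theorem \ref{t3} holds for it as well. By the Maupertuis principle, for every $E>\max c\varphi$ the Hamiltonian $h/(E-c\varphi)$ also gives an analytic geodesic flow with an integral of degree six.

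\section{Summary}

Parabolas bitangent to an irreducible plane cubic produce a Hamiltonian quadratic in the momenta together with an integral $K_1^2K_2$ of degree six. For a suitable nodal cubic the result is the natural system (\ref{H}), (\ref{F}), which is analytic on the whole sphere for all $0<a_1<a_2$ and $b>0$. Its Hamiltonian depends on the parameters through $ba_1$, $ba_2$ and $bc$. For $c\neq0$ the potential is nonconstant, and $H$ and $F$ generate all polynomial integrals.

\end{document}
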